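\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rad}{rad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\title{Noetherian Splinters Need Not Be Weakly $F$-Regular}
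\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime. We construct a two-dimensional local (Noetherian) UFD of characteristic $p$ that is a direct summand of each of its module-finite extensions but has an ideal that is not tightly closed. Thus a Noetherian splinter need not be weakly $F$-regular. The same construction yields an $F$-regular local UFD that is not Cohen--Macaulay, and one that is not catenary. These rings are not excellent: their completions are Stanley--Reisner rings whose coordinate axes lie in the generic formal fiber.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a Noetherian domain of prime characteristic $p$. One can measure the singularities of $A$ by using either the Frobenius map or the finite extensions of $A$, and it is a basic problem to compare the two. We begin with the definitions. For an ideal $I$ and a power $q$ of $p$, let $I^{[q]}$ be the ideal generated by the $q$th powers of the elements of $I$. The \emph{tight closure} $I^*$ consists of those $u\in A$ for which there is a nonzero $c\in A$ with $cu^q\in I^{[q]}$ for all large $q$. The ring $A$ is \emph{weakly $F$-regular} if $I^*=I$ for every ideal $I$, and \emph{$F$-regular} if all of its localizations are weakly $F$-regular. It is a \emph{splinter} if every module-finite ring extension $A\subseteq S$ splits as a map of $A$-modules.

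Hochster and Huneke, who introduced tight closure in \cite{HH90}, proved in \cite{HH94a} that weakly $F$-regular rings are splinters, and that the converse holds for locally excellent Gorenstein rings. Singh \cite{singh} extended the converse to locally excellent $\mathbb Q$-Gorenstein rings, and it is also known for $F$-finite rings whose anticanonical algebra is finitely generated \cite{CEMS}. Brenner and Monsky \cite{BM} showed that an element of $I^*$ need not lie in $IS$ for any module-finite extension $S$, but their ring is not a splinter. The general converse has been a longstanding question; see \cite{singh,DT}.

\begin{question}
Is every Noetherian splinter of prime characteristic weakly $F$-regular?
\end{question}

We show that the answer is no, in every prime characteristic. Our first main result, Theorem~\ref{main}, produces a two-dimensional local unique factorization domain (UFD) that is a splinter and is not weakly $F$-regular. Its completion can be taken to be
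\[
k[[w,x,y,z]]/(wy,\,wz,\,xz).
\]
The dimension is the least possible, since a splinter is normal and so is regular in dimension at most one. Passing to the Henselization gives a counterexample that is Cohen--Macaulay and has a canonical module. Our rings are not excellent, and we do not settle the question for excellent rings.

Our second main result concerns another basic theorem of the subject. A weakly $F$-regular ring is Cohen--Macaulay if it is locally excellent or a homomorphic image of a Cohen--Macaulay ring \cite{HH94b}, and an excellent splinter of characteristic $p$ is Cohen--Macaulay \cite{HH92}. We show that the extra hypotheses cannot be dropped. Theorem~\ref{cones} and the examples after it give a three-dimensional $F$-regular local UFD that is not Cohen--Macaulay, and a four-dimensional one that is not catenary. We know of no earlier examples of either kind.

Both results come from one family of rings. Let $T$ be the complete Stanley--Reisner ring of a simplicial complex $\Delta$. We consider local domains $A$ with completion $T$ such that the prime ideal of each coordinate axis of $\spec T$ lies in the generic formal fiber of $A$, that is, meets $A$ in $(0)$. Such a ring turns out to be weakly $F$-regular exactly when $\Delta$ is a cone. When $\Delta$ is a graph, it is a splinter exactly when $\Delta$ is a tree. A path with three edges is a tree and is not a cone.

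The reason for the difference is as follows. Whether the $\m\cap A$-primary ideals of $A$ are tightly closed, where $\m$ is the maximal ideal of $T$, is decided by equations in $T$ together with the choice of the multiplier $c$. If $\Delta$ is not a cone, there is a nontrivial instance of tight closure in which every element of $\m$ is a multiplier, and no choice of $A$ can remove it. On the other hand, $A$ has far fewer finite extensions than $T$ does. A finite extension of $A$ is free over the fraction field of $A$, so after completion it is free at the generic point of each axis. It therefore cannot pull apart the components of $\spec T$ that meet there. When $\Delta$ is a tree, this lets us build a splitting one edge at a time (Lemma~\ref{tree}).

To produce $A$ we use the method of Fleming, Ji, Loepp, McDonald, Pande, and Schwein \cite{FJLMPS}, which builds on Heitmann's work \cite{heitmann93}. One forms an ascending chain of subrings of $T$, carrying along a growing set of distinguished prime ideals of $T$ whose contractions must remain zero or principal. Each new element is chosen to be transcendental modulo the distinguished primes, and ideals that are not contained in a distinguished prime can be made to descend to $A$. In \cite{FJLMPS} the ring $T$ is a UFD. Ours is not a domain, so we follow \cite{heitmann93} in distinguishing the associated primes of principal ideals. UFDs with a prescribed semilocal generic formal fiber were already constructed by Jensen \cite{jensen}, and we claim no novelty for Section~3 beyond its arrangement; it supplies, with proof, the exact statement we need.

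The closest earlier work on the tight closure side is that of Loepp and Rotthaus \cite{LR}, who constructed a Gorenstein $F$-regular local ring whose completion is not $F$-regular. The idea of placing the bad locus of the completion in the generic formal fiber, which underlies Theorem~\ref{cones}, is theirs. The main new ingredient here is Lemma~\ref{tree}, which shows that control of the generic formal fiber can force all finite extensions to split without making ideals tightly closed.

Throughout, rings are commutative with identity. A \emph{quasi-local} ring has a unique maximal ideal, and a \emph{local} ring is a Noetherian quasi-local ring. We write $\rad B$ for the Jacobson radical of a ring $B$, and put $\|B\|=\max(|B|,\aleph_0)$. Section~2 gathers known results, Section~3 constructs the rings, Section~4 answers the question above, and Section~5 treats the $F$-regular examples.

\section{Preliminary Lemmas}

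We need two tools for building rings, one for building finite extensions, and some facts about Stanley--Reisner rings. The first lemma recognizes a subring with a given completion.

\begin{lemma}[{\cite[Proposition 1]{heitmann94}}]\label{machine}
Let $(T,\m)$ be a complete local ring and let $A$ be a quasi-local subring with maximal ideal $\m\cap A$. Suppose that $A\to T/\m^2$ is surjective and that $\fa T\cap A=\fa$ for all finitely generated ideals $\fa$ of $A$. Then $A$ is Noetherian and the natural map $\widehat A\to T$ is an isomorphism.
\end{lemma}

The second is a form of prime avoidance for cosets.

\begin{lemma}[{\cite[Lemma 3]{heitmann93}}]\label{avoid}
Let $(T,\m)$ be a local ring, let $C\subseteq\spec T$ and $D\subseteq T$ satisfy $|C\times D|<|T/\m|$, and let $\fa$ be an ideal contained in no member of $C$. Then some element of $\fa$ lies in none of the cosets $t+\fq$ with $t\in D$ and $\fq\in C$.
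\end{lemma}

The third is needed only to show that certain rings are not splinters, and so plays no part in the counterexamples.

\begin{lemma}[{\cite[Lemma 2.2]{HL}}]\label{equational}
Let $A$ be a Noetherian domain of characteristic $p$, let $I$ be an ideal, and let $\eta\in H^i_I(A)$. If the images of $\eta$ under all iterates of Frobenius lie in a finitely generated submodule, then $\eta$ maps to zero in $H^i_I(S)$ for some module-finite extension domain $S$ of $A$.
\end{lemma}

Let $k$ be a field and let $\Delta$ be a finite simplicial complex with nonempty vertex set $V$. The \emph{complete Stanley--Reisner ring} $k[[\Delta]]$ is the quotient of $k[[x_v\mid v\in V]]$ by the ideal generated by the monomials $\prod_{v\in\sigma}x_v$ with $\sigma\notin\Delta$. It is the completion of the $\mathbb Z^V$-graded ring $k[\Delta]$ defined by the same monomials. Each of its elements is uniquely a formal $k$-linear combination of monomials whose supports are faces of $\Delta$, and its dimension is the largest cardinality of a face. For $v\in V$ we set
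\[
\fq_v=(x_w\mid w\neq v).
\]
This is a nonmaximal prime ideal, with $k[[\Delta]]/\fq_v=k[[x_v]]$. We call $\Delta$ a \emph{cone} if some vertex belongs to every facet. A connected graph is a cone precisely when it is a \emph{star}, meaning that some vertex lies on every edge.

The following statements are immediate from Hochster's formula \cite[Theorem 5.3.8]{BH}.

\begin{lemma}\label{hochster}
The degree zero part of the $i$th local cohomology module of $k[\Delta]$, with support in the ideal of the variables, has the same dimension over $k$ as $\widetilde H_{i-1}(\Delta;k)$. If $\Delta$ is connected and has at least two vertices, then $\depth k[[\Delta]]\geq2$.
\end{lemma}

\section{The Construction}

The following hypotheses are in force for the whole of this section.

\begin{assumption}\label{assT}
The complete local ring $(T,\m)$ contains a field, has depth at least two, and satisfies $|T|=|T/\m|$. The set $\cG$ is a finite set of nonmaximal prime ideals of $T$ that contains $\Ass T$.
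\end{assumption}

Since $T$ is complete of positive dimension, it is uncountable.

\begin{definition}
A subring $R$ of $T$ is a \emph{$\cG$-subring} if
\begin{enumerate}[label=(G.\arabic*)]
\item\label{G1} $R$ is a quasi-local UFD with maximal ideal $\m\cap R$;
\item\label{G2} $\fq\cap R=(0)$ for all $\fq\in\cG$; and
\item\label{G3} $\fq\cap R=\pi R$ whenever $\pi$ is a prime element of $R$ and $\fq\in\Ass(T/\pi T)$.
\end{enumerate}
The \emph{distinguished set} $\cQ_R$ is the union of $\cG$ and the sets $\Ass(T/\pi T)$, where $\pi$ runs over the prime elements of $R$. We say that $R$ is \emph{small} if $|R|<|T|$. A $\cG$-subring $S\supseteq R$ is an \emph{extension} of $R$ if every prime element of $R$ is prime in $S$.
\end{definition}

\begin{remark}
By \ref{G2}, nonzero elements of $R$ are nonzerodivisors on $T$. Hence $\depth T_\fq=1$ for $\fq\in\cQ_R\setminus\cG$, and $\m\notin\cQ_R$. Also $|\cQ_R|\leq\|R\|$. By \ref{G3}, an element of $R$ not divisible by the prime $\pi$ is a nonzerodivisor on $T/\pi T$, and $\pi T\cap R=\pi R$. Cancelling one prime factor at a time then gives
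\begin{equation}\label{principal}
rT\cap R=rR\quad\text{for all }r\in R.
\end{equation}
\end{remark}

For $\fq\in\cQ_R$, we call $x\in T$ \emph{transcendental at $\fq$} if its image in $T/\fq$ is transcendental over $R/(\fq\cap R)$. Our first lemma provides elements of this kind.

\begin{lemma}\label{choose}
Let $R$ be a small $\cG$-subring, let $\fa$ be an ideal of $T$ contained in no member of $\cQ_R$, and let $f_1,d_1,\dots,f_r,d_r\in T$. There is a $w\in\fa$ such that $f_i+d_iw$ is transcendental at $\fq$ whenever $\fq\in\cQ_R$ and $d_i\notin\fq$.
\end{lemma}

\begin{proof}
At most $\|R\|$ elements of the domain $T/\fq$ are algebraic over $R/(\fq\cap R)$. If $d_i\notin\fq$, the map $w+\fq\mapsto f_i+d_iw+\fq$ is injective, so at most $\|R\|$ cosets $w+\fq$ must be excluded. Let $D$ contain a representative of each excluded coset, for all $i$ and $\fq$. Then $|\cQ_R\times D|\leq\|R\|<|T/\m|$, and Lemma~\ref{avoid} applies.
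\end{proof}

Next we adjoin such an element. We will need the freedom to test transcendence with different generators at different primes.

\begin{lemma}\label{adjoin}
Let $R$ be a $\cG$-subring with fraction field $K$, let $W=R\setminus\{0\}$, and let $x\in T$. Suppose that for each $\fq\in\cQ_R$ there is an element $x_\fq\in T$, transcendental at $\fq$, such that $K[x_\fq]=K[x]$ inside $W^{-1}T$. Then $R$ has an extension $S$ containing $K[x]\cap T$ with $\|S\|=\|R\|$.
\end{lemma}

\begin{proof}
Put $S_0=K[x]\cap T$, and let $S\subseteq T$ be the localization of $S_0$ at $\m\cap S_0$. Clearly $\|S\|=\|R\|$. Given $\fq\in\cQ_R$ and a nonzero $f\in S_0$, we can write
\[
r'f=r\,g(x_\fq),
\]
where $r,r'\in W$ are coprime and $g\in R[X]$ is primitive. As $\fq\cap R$ is zero or is generated by a prime element, $g$ is nonzero modulo $\fq\cap R$. Thus $g(x_\fq)\notin\fq$.

If $\fq\in\cG$, it follows that $f\notin\fq$. So $S$ satisfies \ref{G2}; in particular it is a domain. Transcendence at such a $\fq$ also shows that $K[x]$ is a polynomial ring over $K$.

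Now let $\fq\in\Ass(T/\pi T)$ for a prime element $\pi$ of $R$, and suppose that $f\in\fq$. Then $r\in\fq\cap R=\pi R$, so $\pi$ does not divide $r'$, and $r'$ is a nonzerodivisor on $T/\pi T$. Since $r'f\in\pi T$, we get $f\in\pi T$, and so $f/\pi\in K[x]\cap T=S_0$. After localizing, we have shown that
\begin{equation}\label{contract}
\fq\cap S=\pi S\quad\text{for all }\fq\in\Ass(T/\pi T).
\end{equation}
In particular $\pi$ is prime in $S$.

The nonunits of $S$ lie in $\m$, so by Krull's intersection theorem $S$ satisfies the ascending chain condition on principal ideals. The set $W$ is generated by units and prime elements of $S$, and $W^{-1}S$ is a localization of $K[x]$, hence a principal ideal domain. By Nagata's criterion, these three facts imply that $S$ is a UFD. This proves \ref{G1}.

To check \ref{G3}, let $\rho$ be a prime element of $S$ and let $\fq\in\Ass(T/\rho T)$, so that $\depth T_\fq=1$. If $\fq\cap R\neq(0)$, then $\fq$ contains a prime element $\pi$ of $R$. Since $\pi$ is a nonzerodivisor and $\depth T_\fq=1$, we have $\fq\in\Ass(T/\pi T)$, and $\fq\cap S$ has height one by \eqref{contract}. If $\fq\cap R=(0)$, then $\fq\cap S$ survives in $W^{-1}S$ and again has height one. In both cases $\fq\cap S=\rho S$.
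\end{proof}

We can now enlarge a $\cG$-subring so as to move it toward the contraction hypothesis of Lemma~\ref{machine}. The argument is a rearrangement of that of \cite[Lemma 4]{heitmann93}.

\begin{lemma}\label{closeup}
Let $R$ be a small $\cG$-subring, let $a_1,\dots,a_n\in R$, and let $c\in(a_1,\dots,a_n)T\cap R$. Then $R$ has an extension $S$ with $\|S\|=\|R\|$ and $c\in(a_1,\dots,a_n)S$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being \eqref{principal}. Let $n\geq2$. We may assume that all $a_i$ are nonzero. By \eqref{principal}, their greatest common divisor divides $c$ in $R$, so we may also assume that it is $1$.

Let $d$ be the greatest common divisor of $a_1,\dots,a_{n-1}$, write $a_i=db_i$ for $i<n$, and put $\fb=(b_1,\dots,b_{n-1})T$. Then $c=dy+a_nz$ for some $y\in\fb$ and $z\in T$. Each $\fq\in\cQ_R$ contracts to a proper principal ideal of $R$. Hence $\fq$ does not contain $\fb$, and does not contain both $d$ and $a_n$. By Lemma~\ref{choose} there is a $w\in\fb$ such that, for all $\fq\in\cQ_R$, the element $y'=y-a_nw$ is transcendental at $\fq$ if $a_n\notin\fq$, and $z'=z+dw$ is transcendental at $\fq$ if $d\notin\fq$.

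We have $c=dy'+a_nz'$, so $K[y']=K[z']$, where $K=\Frac R$. Lemma~\ref{adjoin} gives an extension $R'$ of $R$ containing $y'$ and $z'$, with $\|R'\|=\|R\|$. Since $y'\in\fb\cap R'$, the induction hypothesis gives an extension $S$ of $R'$ with $\|S\|=\|R\|$ and $y'\in(b_1,\dots,b_{n-1})S$. Then $c\in(a_1,\dots,a_n)S$.
\end{proof}

\begin{lemma}\label{unions}
The union $R$ of a well-ordered chain of $\cG$-subrings $R_\alpha$, each an extension of its predecessors, is a $\cG$-subring and is an extension of every $R_\alpha$.
\end{lemma}

\begin{proof}
Clearly $R$ is a quasi-local domain with maximal ideal $\m\cap R$ and satisfies \ref{G2}. Let $\pi$ be prime in $R_\alpha$ and let $\fq\in\Ass(T/\pi T)$. Then $\fq\cap R_\beta=\pi R_\beta$ for all $\beta\geq\alpha$, so $\fq\cap R=\pi R$, and $\pi$ is prime in $R$. Every nonzero nonunit of $R$ is a product of such elements $\pi$. Thus $R$ is a UFD in which each prime element is an associate of some such $\pi$, and \ref{G3} follows.
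\end{proof}

\begin{thm}\label{existence}
Under Assumption~\ref{assT}, there is a local UFD $A\subseteq T$ with $\widehat A=T$ such that
\begin{enumerate}
\item $\fq\cap A=(0)$ for all $\fq\in\cG$, and
\item\label{extended} $\fa=(\fa\cap A)T$ for every proper ideal $\fa$ of $T$ that has grade at least two and is contained in no member of $\cG$.
\end{enumerate}
\end{thm}

\begin{proof}
Call an ideal \emph{large} if it is as in \eqref{extended}. A large ideal lies in no prime $\fq$ with $\depth T_\fq\leq1$, and hence in no member of any distinguished set. The ideal $\m$ is large, and a product of large ideals is large.

Consider two kinds of tasks: pairs $(g,\fa)$ with $g\in T$ and $\fa$ large, and finite sequences $(c,a_1,\dots,a_n)$ in $T$ with $c\in(a_1,\dots,a_n)T$. There are $\kappa=|T|$ tasks. List them in a sequence indexed by the ordinals below $\kappa$ so that each occurs $\kappa$ times, and hence at arbitrarily late stages.

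We define a chain of extensions $(R_\alpha)_{\alpha<\kappa}$ with $\|R_\alpha\|\leq\max(|\alpha|,\aleph_0)$; in particular each $R_\alpha$ is small. Let $R_0$ be the prime field of $T$. At limit ordinals take unions, using Lemma~\ref{unions}. Suppose that $R_\alpha$ is defined. If task $\alpha$ is $(g,\fa)$, Lemma~\ref{choose} gives an element of $g+\fa$ that is transcendental at every member of $\cQ_{R_\alpha}$, and Lemma~\ref{adjoin} gives an extension $R_{\alpha+1}$ containing it. If task $\alpha$ is $(c,a_1,\dots,a_n)$ and all its entries lie in $R_\alpha$, Lemma~\ref{closeup} gives an extension $R_{\alpha+1}$ with $c\in(a_1,\dots,a_n)R_{\alpha+1}$. Otherwise put $R_{\alpha+1}=R_\alpha$.

The union $A$ of the chain is a $\cG$-subring by Lemma~\ref{unions}. The tasks of the first kind make $A\to T/\fa$ surjective for every large $\fa$, and in particular for $\fa=\m^2$. Any finite subset of $A$ lies in some $R_\alpha$, so the tasks of the second kind ensure that finitely generated ideals of $A$ are contracted from $T$. By Lemma~\ref{machine}, $A$ is Noetherian with completion $T$. Finally, if $\fa$ is large, the surjectivity of $A\to T/\m\fa$ gives $\fa=(\fa\cap A)T+\m\fa$, and \eqref{extended} follows from Nakayama's lemma.
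\end{proof}

\section{The Main Theorem}

The rest of the paper studies rings of the following kind.

\begin{assumption}\label{assA}
The field $k$ has characteristic $p>0$, and $T=k[[\Delta]]$ has maximal ideal $\m$. The ring $A$ is a local domain with $\widehat A=T$, and $\fq_v\cap A=(0)$ for every vertex $v$ of $\Delta$.
\end{assumption}

Suppose that $|k|=2^{\aleph_0}$ and that $\Delta$ is connected with at least two vertices. Then $|T|=|k|$, and $\depth T\geq2$ by Lemma~\ref{hochster}. Theorem~\ref{existence}, applied with $\cG=\Ass T\cup\{\fq_v\mid v\in V\}$, therefore gives a UFD satisfying Assumption~\ref{assA}.

We first find an ideal that is not tightly closed.

\begin{lemma}\label{noncone}
Under Assumption~\ref{assA}, if $\Delta$ is not a cone, then $A$ is not weakly $F$-regular.
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_r$ be the facets of $\Delta$, and put $u_i=\prod_{v\in\sigma_i}x_v$. Choose $N>\dim T$, and let
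\[
J=(u_1-u_2,\ \dots,\ u_1-u_r)+\m^N.
\]
Let $\ell\colon T\to k$ send a series to the sum of the coefficients of $u_1,\dots,u_r$. No facet contains another, so for $f\in T$ and any $i$, the value $\ell(fu_i)$ is the constant term of $f$. Also $\ell(\m^N)=0$. Thus $\ell(J)=0$ and $\ell(u_1)=1$, which shows that $u_1\notin J$.

Let $v$ be a vertex. Since $\Delta$ is not a cone, some facet $\sigma_i$ omits $v$, and then $x_vu_i=0$. For every power $q$ of $p$ we obtain
\[
x_vu_1^q=x_v(u_1-u_i)^q\in J^{[q]}.
\]
Hence $\m u_1^q\subseteq J^{[q]}$.

As $J$ is $\m$-primary, the ideal $I=J\cap A$ satisfies $IT=J$, and there is a $u\in A$ with $u-u_1\in J$. Then $u\notin I$. For any nonzero $c\in\m\cap A$ and all $q$, faithful flatness gives
\[
cu^q\in J^{[q]}\cap A=I^{[q]}T\cap A=I^{[q]}.
\]
So $u\in I^*\setminus I$.
\end{proof}

The next lemma is the central step. It does not involve the characteristic.

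\begin{lemma}\label{tree}
Let $\Delta$ be a tree with at least one edge, and let $T=k[[\Delta]]$. Let $B$ be a module-finite $T$-algebra such that $B_{\fq_v}$ is a nonzero free $T_{\fq_v}$-module for every vertex $v$. Then $T\to B$ splits as a map of $T$-modules.
\end{lemma}

\begin{proof}
For a vertex $v$ and an edge $e=\{v,w\}$, consider the quotients $T_v=k[[x_v]]$ and $T_e=k[[x_v,x_w]]$ of $T$. Because $\Delta$ is connected, comparison of coefficients shows that
\begin{equation}\label{glue}
T=\Big\{(f_e)\in\prod_eT_e\ \Big|\ f_e\text{ and }f_{e'}\text{ have the same image in }T_v\text{ whenever }v\in e\cap e'\Big\}.
\end{equation}
We will replace $B$ by a free algebra over each $T_v$ and each $T_e$, choose compatible functionals at the closed points, and lift them first to the vertices and then to the edges.

\emph{Step 1: the vertex algebras.} Let $K_v=k((x_v))$ be the residue field of $T_{\fq_v}$. The ring $L_v=B\otimes_TK_v$ is a nonzero finite $K_v$-algebra, so $(L_v)_{\mathrm{red}}$ is a finite product of finite field extensions of $K_v$. Let $N_v$ be the integral closure of $T_v$ in $(L_v)_{\mathrm{red}}$. Since $T_v$ is a complete discrete valuation ring, $N_v$ is a finite free $T_v$-module. The natural map $B\to(L_v)_{\mathrm{red}}$ has image in $N_v$.

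\emph{Step 2: the edge algebras.} Let $B_e$ be the quotient of $B\otimes_TT_e$ by its $T_e$-torsion, and put
\[
C_e=\bigcap_{\height\p=1}(B_e)_\p\ \subseteq\ B_e\otimes_{T_e}\Frac T_e,
\]
the intersection being over the height one primes of $T_e$. This is a $T_e$-algebra. As a module it is the double dual of $B_e$, so it is finitely generated and reflexive, and $(C_e)_\p=(B_e)_\p$ when $\height\p=1$. Since $T_e$ is regular local of dimension two, $C_e$ is free.

Let $e=\{v,w\}$. The prime $\p=x_wT_e$ is the image of $\fq_v$. By hypothesis $(B\otimes_TT_e)_\p$ is free, so it is equal to $(C_e)_\p$. Consequently $C_e\otimes_{T_e}K_v=L_v$, and the finite free $T_v$-algebra $C_e/x_wC_e$ is a subring of $L_v$. Its elements are integral over $T_v$. We therefore have a homomorphism of $T$-algebras
\[
\iota_{e,v}\colon C_e\longrightarrow N_v
\]
with kernel $\sqrt{x_wC_e}$, whose composite with $B\to C_e$ is the natural map $B\to N_v$.

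Every maximal ideal of $C_e$ contains this kernel, and $N_v$ is integral over the image. Hence the maximal ideals of $C_e$ are exactly the preimages of the maximal ideals of $N_v$. It follows that $\iota_{e,v}$ induces an \emph{injection} of nonzero finite-dimensional $k$-algebras
\[
\overline C_e=C_e/\rad C_e\ \hookrightarrow\ \overline N_v=N_v/\rad N_v.
\]

\emph{Step 3: functionals at the closed points.} We choose $k$-linear maps $\rho_v\colon\overline N_v\to k$ and $\rho_e\colon\overline C_e\to k$, all sending $1$ to $1$, such that $\rho_v$ restricts to $\rho_e$ whenever $v\in e$. Fix a root $v_0$ of the tree, and take any $\rho_{v_0}$ with $\rho_{v_0}(1)=1$. Suppose that $\rho_v$ has been chosen and that $e=\{v,w\}$ leads away from the root. Let $\rho_e$ be the restriction of $\rho_v$ to $\overline C_e$, and let $\rho_w$ be any extension of $\rho_e$ along the injection $\overline C_e\hookrightarrow\overline N_w$. Since $\Delta$ is a tree, this defines each functional exactly once.

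\emph{Step 4: lifting.} As $N_v$ is free over $T_v$, the composite $N_v\to\overline N_v\xrightarrow{\rho_v}k$ lifts to a $T_v$-linear map $\lambda_v\colon N_v\to T_v$. For an edge $e=\{v,w\}$, the maps $\lambda_v\iota_{e,v}\colon C_e\to T_v$ and $\lambda_w\iota_{e,w}\colon C_e\to T_w$ have the same composite to $k$, namely the map given by $\rho_e$. Together they define a $T_e$-linear map
\[
C_e\longrightarrow T_v\times_kT_w=T_e/(x_vx_w).
\]
As $C_e$ is free, this lifts to a $T_e$-linear map $\varphi_e\colon C_e\to T_e$.

Let $b\in B$, and use the same letter for its images in $C_e$ and $N_v$. If $v\in e$, the image of $\varphi_e(b)$ in $T_v$ is $\lambda_v(b)$, which does not depend on $e$. By \eqref{glue}, the family $(\varphi_e(b))_e$ is an element $\varphi(b)$ of $T$. The resulting map $\varphi\colon B\to T$ is $T$-linear, and $\varphi(1)$ has constant term $1$. So $\varphi(1)$ is a unit, and $\varphi(1)^{-1}\varphi$ is a splitting.
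\end{proof}

\begin{thm}\label{main}
Let $\Delta$ be a tree with at least one edge. Then every ring $A$ satisfying Assumption~\ref{assA} is a splinter. If $\Delta$ is not a star, then no such ring is weakly $F$-regular.

In particular, for every prime $p$ there is a two-dimensional local UFD of characteristic $p$ that is a splinter and is not weakly $F$-regular.
\end{thm}

\begin{proof}
Let $A\subseteq S$ be a module-finite ring extension, and put $K=\Frac A$ and $B=S\otimes_AT$. Since $\fq_v\cap A=(0)$, the ring $T_{\fq_v}$ is a $K$-algebra. Hence
\[
B_{\fq_v}=(S\otimes_AK)\otimes_KT_{\fq_v}
\]
is free over $T_{\fq_v}$, and it is nonzero because $K\subseteq S\otimes_AK$. By Lemma~\ref{tree}, evaluation at $1$ is a surjection $\Hom_T(B,T)\to T$. This map is obtained from the evaluation map $\Hom_A(S,A)\to A$ by the faithfully flat base change $A\to T$. So the latter map is surjective, and $A\to S$ splits. Thus $A$ is a splinter.

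The second assertion is Lemma~\ref{noncone}. For the last, let $\Delta$ be a path with three edges, let $k$ be a field of characteristic $p$ and cardinality $2^{\aleph_0}$, and take the UFD given by Theorem~\ref{existence}. Its dimension is $\dim T=2$.
\end{proof}

\begin{example}\label{path}
For the path with three edges, $T=k[[w,x,y,z]]/(wy,wz,xz)$, and the failure of weak $F$-regularity is already visible in $\m/\m^2$. Indeed,
\[
w\cdot w^q=w(w-z)^q,\qquad x\cdot w^q=x(w-z)^q,\qquad y\cdot w^q=z\cdot w^q=0.
\]
Let $I=\big((w-z)T+\m^2\big)\cap A$, and choose $u\in A$ with $u\equiv w$ modulo $\m^2$. As in the proof of Lemma~\ref{noncone}, we have $u\in I^*\setminus I$. By Theorem~\ref{main}, however, $u\notin IS$ for every module-finite extension $S$ of $A$.
\end{example}

\begin{example}
Let $A$ be a UFD as in Example~\ref{path}. Its Henselization $A^h$ is a two-dimensional normal local domain with completion $T$. Since $A^h$ is algebraic over $A$, each of its nonzero ideals has nonzero intersection with $A$. Thus $A^h$ also satisfies Assumption~\ref{assA}, and it is a splinter that is not weakly $F$-regular.

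The ring $T$ is Cohen--Macaulay, and its localizations at nonmaximal primes are hypersurfaces, so its canonical module is locally free on the punctured spectrum. By Elkik's theorem \cite[Th\'eor\`eme 3]{elkik}, a finitely generated module over the completion of a Henselian local ring that is locally free on the punctured spectrum is the completion of a finitely generated module over that ring. Hence $A^h$ has a canonical module.
\end{example}

\section{The $F$-Regular Case}

We now prove the converse of Lemma~\ref{noncone}, for complexes of any dimension. Write $F^e_*A$ for $A$ regarded as a module over itself through the $e$th iterate of Frobenius. The purity statement below is the usual substitute for strong $F$-regularity in rings that are not $F$-finite, called $F$-pure regularity in \cite{DS}. Its proof uses a variant of the standard Frobenius splitting of a Stanley--Reisner ring \cite{HR}.

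\begin{thm}\label{cones}
Under Assumption~\ref{assA}, the following are equivalent:
\begin{enumerate}
\item\label{c1} $\Delta$ is a cone;
\item\label{c2} for every nonzero $c\in A$, the map $A\to F^e_*A$ sending $1$ to $c$ is pure for all large $e$;
\item\label{c3} $A$ is $F$-regular;
\item\label{c4} $A$ is weakly $F$-regular.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that \eqref{c1} holds, and let $t$ be a vertex lying in every facet. Let $c\in A$ be nonzero. Since $c\notin\fq_t$, the series $c$ has a term $\gamma x_t^n$ with $\gamma\neq0$. Let $q=p^e>n$. Choose a $k^q$-linear map $k\to k^q$ sending $\gamma$ to $1$, and follow it by the $q$th root map $k^q\to k$. This gives an additive map $s\colon k\to k$ with $s(\alpha^q\beta)=\alpha s(\beta)$ and $s(\gamma)=1$.

Let $\varepsilon$ be the exponent vector of $x_t$, and define an additive endomorphism of $k[[x_v\mid v\in V]]$ by
\[
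\theta\Big(\sum_\mu\alpha_\mu x^\mu\Big)=\sum_\mu s(\alpha_{q\mu+n\varepsilon})\,x^\mu.
\]
Because $n<q$, comparison of coefficients gives $\theta(f^qg)=f\theta(g)$. If the support of $\mu$ is a face of $\Delta$, so is the support of $q\mu+n\varepsilon$, by the choice of $t$. Hence $\theta$ preserves the defining ideal of $T$, and induces a $T$-linear map $F^e_*T\to T$. The constant term of $\theta(c)$ is $s(\gamma)=1$. So the map $T\to F^e_*T$ sending $1$ to $c$ splits. Its composite with the pure map $A\to T$ is pure over $A$, and factors through the map in \eqref{c2}. This proves \eqref{c2}.

Purity is preserved by localization, so if \eqref{c2} holds for $A$, it holds for every localization $A'$ of $A$. Suppose that $u\in I^*$ for an ideal $I$ of $A'$, with $cu^q\in I^{[q]}$ for some nonzero $c$ and all large $q$. For large $e$, the pure map $A'\to F^e_*A'$ sending $1$ to $c$ then takes $u$ into $I\cdot F^e_*A'$, and so $u\in I$. Thus \eqref{c2} implies \eqref{c3}. Clearly \eqref{c3} implies \eqref{c4}, and \eqref{c4} implies \eqref{c1} by Lemma~\ref{noncone}.
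\end{proof}

For graphs we now have a complete description of both properties.

\begin{cor}
Under Assumption~\ref{assA}, if $A$ is a splinter, then $\widetilde H_j(\Delta;k)=0$ for all $j$. If $\Delta$ is a connected graph with at least one edge, then $A$ is a splinter if and only if $\Delta$ is a tree, and $A$ is weakly $F$-regular if and only if $\Delta$ is a star.
\end{cor}

\begin{proof}
The maps $A\to T\leftarrow k[\Delta]$ identify the local cohomology modules of these rings at the maximal ideals lying under $\m$, compatibly with Frobenius. Suppose that $\widetilde H_{i-1}(\Delta;k)\neq0$. By Lemma~\ref{hochster}, the degree zero part of the $i$th module is a nonzero finite-dimensional $k$-vector space. It is stable under Frobenius, and it generates a submodule of finite length over $T$, hence over $A$. By Lemma~\ref{equational}, some nonzero local cohomology class of $A$ dies in a module-finite extension, which therefore does not split. This proves the first statement. The rest follows from Theorems~\ref{main} and~\ref{cones}.
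\end{proof}

We finish with the two $F$-regular rings announced in the introduction. In both examples $k$ is a field of characteristic $p$ and cardinality $2^{\aleph_0}$, and $A$ is the UFD given by Theorem~\ref{existence} with $\cG=\Ass T\cup\{\fq_v\mid v\in V\}$.

\begin{example}
Let $\Delta$ consist of two solid triangles that share one vertex, so that
\[
T=k[[t,x_1,x_2,y_1,y_2]]/(x_iy_j\mid 1\leq i,j\leq2).
\]
Then $\Delta$ is a cone, and $A$ is $F$-regular by Theorem~\ref{cones}. The ring $T/tT$ defines two planes meeting in a point and has depth one, so $\dim A=3$ and $\depth A=2$. Thus $A$ is an $F$-regular local UFD, and in particular a splinter, that is not Cohen--Macaulay. Since normal rings of dimension at most two are Cohen--Macaulay, no example of smaller dimension exists.
\end{example}

\begin{example}
Let $\Delta$ consist of a solid tetrahedron and a solid triangle that share one vertex, so that
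\[
T=k[[t,x_1,x_2,x_3,y_1,y_2]]/(x_iy_j\mid 1\leq i\leq3,\ 1\leq j\leq2).
\]
Again $A$ is $F$-regular, and $\dim A=4$. Consider the prime ideal $\fq=(x_1,x_2,x_3,y_1-t,y_2-t)$. We have $T/\fq\cong k[[t]]$, and $T_\fq$ is regular of dimension two. The only primes containing $\fq$ are $\fq$ and $\m$, so $\fq$ has grade two and is contained in no member of $\cG$. By Theorem~\ref{existence}, the prime $\p=\fq\cap A$ satisfies $\p T=\fq$. Flatness gives $\height\p=2$ and $\dim A/\p=1$. Hence there is a saturated chain of primes of length three from $(0)$ to the maximal ideal of $A$, and $A$ is an $F$-regular local UFD that is not catenary. For noncatenary UFDs without the condition of $F$-regularity, see \cite{ABKLS}.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABKLS} C.~I. Avery, C.~Booms, T.~M. Kostolansky, S.~Loepp, and A.~Semendinger, \emph{Characterization of completions of noncatenary local domains and noncatenary local UFDs}, J. Algebra \textbf{524} (2019), 1--18.

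\bibitem{BM} H.~Brenner and P.~Monsky, \emph{Tight closure does not commute with localization}, Ann. of Math. (2) \textbf{171} (2010), 571--588.

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge University Press, 1998.

\bibitem{CEMS} A.~Chiecchio, F.~Enescu, L.~E. Miller, and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018), 171--206.

\bibitem{DS} R.~Datta and K.~E. Smith, \emph{Frobenius and valuation rings}, Algebra Number Theory \textbf{10} (2016), 1057--1090.

\bibitem{DT} R.~Datta and K.~Tucker, \emph{On some permanence properties of (derived) splinters}, Michigan Math. J. \textbf{73} (2023), 371--400.

\bibitem{elkik} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

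\bibitem{FJLMPS} S.~M. Fleming, L.~Ji, S.~Loepp, P.~M. McDonald, N.~Pande, and D.~Schwein, \emph{Completely controlling the dimensions of formal fiber rings at prime ideals of small height}, J. Commut. Algebra \textbf{11} (2019), 363--388.

\bibitem{heitmann93} R.~C. Heitmann, \emph{Characterization of completions of unique factorization domains}, Trans. Amer. Math. Soc. \textbf{337} (1993), 379--387.

\bibitem{heitmann94} R.~C. Heitmann, \emph{Completions of local rings with an isolated singularity}, J. Algebra \textbf{163} (1994), 538--567.

\bibitem{HH90} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c{c}on--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990), 31--116.

\bibitem{HH92} M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem{HH94a} M.~Hochster and C.~Huneke, \emph{Tight closure of parameter ideals and splitting in module-finite extensions}, J. Algebraic Geom. \textbf{3} (1994), 599--670.

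\bibitem{HH94b} M.~Hochster and C.~Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. \textbf{346} (1994), 1--62.

\bibitem{HR} M.~Hochster and J.~L. Roberts, \emph{The purity of the Frobenius and local cohomology}, Adv. Math. \textbf{21} (1976), 117--172.

\bibitem{HL} C.~Huneke and G.~Lyubeznik, \emph{Absolute integral closure in positive characteristic}, Adv. Math. \textbf{210} (2007), 498--504.

\bibitem{jensen} D.~Jensen, \emph{Completions of UFDs with semi-local formal fibers}, Comm. Algebra \textbf{34} (2006), 347--360.

\bibitem{LR} S.~Loepp and C.~Rotthaus, \emph{Some results on tight closure and completion}, J. Algebra \textbf{246} (2001), 859--880.

\bibitem{singh} A.~K. Singh, \emph{$\mathbb Q$-Gorenstein splinter rings of characteristic $p$ are $F$-regular}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999), 201--205.

\end{thebibliography}

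\end{document}
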